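\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\def\bbZ{{\mathbb Z}}
\def\bbE{{\bf E}}
\def\bbP{{\bf P}}
\def\sfN{{\mathsf N}}
\def\eps{\varepsilon}
\def\La{\Lambda}
\def\nto{\nrightarrow}
\def\qed{\hfill $\square$}
\newcommand{\tin}[1]{\xrightarrow{\,#1\,}}

\begin{document}

\title{The critical frog model dies out}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the frog model with death on $\bbZ^d$. Active particles
perform independent simple random walks, die before each step with
probability $1-p$, and wake up the sleeping particles that they meet.
We prove that, for every $d\ge2$ and every i.i.d.\ initial
configuration, the survival probability is continuous in $p\in[0,1)$.
In particular, the process dies out at its critical point. The main
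tool is a gluing inequality of the kind conjectured by Kozma and
Nitzan for Bernoulli percolation. We prove it for directed random
graphs whose edges need not be positively correlated. The method also
shows that the critical nearest-neighbour epidemic with removal dies
out in every dimension $d\ge2$.
\\[.3cm] {\bf Keywords:} frog model, continuity of the phase
transition, directed percolation, gluing inequality
\end{abstract}

\section{Introduction and results}
\label{intro}

This paper is about the frog model with death, a discrete time
particle system on $\bbZ^d$. Initially the sites hold independent
numbers of particles (frogs), distributed as a nonnegative integer
random variable~$\eta$. The basic case is $\eta\equiv1$. The frogs at
the origin are active and the others sleep. At each unit of time an
active frog dies with probability $1-p$, and otherwise jumps to a
uniformly chosen neighbour, where it activates any frogs that are
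still asleep. The process {\it survives\/} if there are active frogs
at all times.

For $p=1$ and $\eta\equiv1$, Alves, Machado and Popov~\cite{AMP1}
showed that the visited region grows linearly and has an asymptotic
shape. In~\cite{AMP2} the same authors introduced death and found a
phase transition. Write $\theta(p)$ for the survival probability and
$p_c=\inf\{p:\theta(p)>0\}$. They proved that $p_c<1$ if $d\ge2$ and
$\bbP[\eta\ge1]>0$, and that $p_c>0$ if
$\bbE(\log(\eta\vee1))^d<\infty$.

For Poisson frogs with a fixed lifespan, Angel, de la Riva, Hermon and
Shi~\cite{ARHS} proved that the transition is sharp, and M\"onch and
Klippel~\cite{MK} studied the regularity of the critical curve. These
works do not decide whether the process can survive at a nontrivial
critical point. To our knowledge, this was not known in any dimension
$d\ge2$.

Survival can be described without reference to time. Sample the walks
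and lifetimes of all frogs in advance. Let the {\it range\/} $R_x$ be
the set of sites other than~$x$ that the frogs from~$x$ will visit if
they are activated. A {\it chain\/} is a sequence $x_0,\ldots,x_k$,
$k\ge0$, with $x_{i+1}\in R_{x_i}$ for all $i<k$. We write $S\to T$ if
some chain starts in~$S$ and ends in~$T$, and we call
$C(S)=\{y:S\to y\}$ the {\it cluster\/} of~$S$. For $p<1$ all
lifetimes are finite, so
\[
\theta(p)=\bbP[\,|C(0)|=\infty\,].
\]
Here is our main result.

\begin{thm}
\label{main}
Let $d\ge2$ and $\bbP[\eta\ge1]>0$. Then $\theta$ is continuous on
$[0,1)$. In particular, $\theta(p_c)=0$.
\end{thm}

No moment condition on $\eta$ is needed. In fact the proof uses very
little about the ranges. Let $\cal P$ be the space of laws of finite
sets $R\subset\bbZ^d\setminus\{0\}$ such that $R\cup\{0\}$ is
connected, equipped with the total variation distance. For
$\nu\in\cal P$, let the sets $R_x-x$ be independent with law~$\nu$, and
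put $\theta(\nu)=\bbP_\nu[|C(0)|=\infty]$. Let
$\La_n=[-n,n]^d\cap\bbZ^d$. We call $\nu$ {\it regular\/} if
\begin{itemize}
\item[(R1)] $\nu$ is invariant under permutations and reflections of
the coordinates;
\item[(R2)] $\nu[R=\emptyset]>0$;
\item[(R3)] $\sigma_m(\nu):=\nu[R\cup\{0\}\supset\La_m]>0$ for every
$m\ge1$.
\end{itemize}

\begin{thm}
\label{general}
Let $d\ge2$ and let $\nu\in\cal P$ be regular. Then
$\theta:{\cal P}\to[0,1]$ is continuous at~$\nu$. Moreover, for every
$\eps>0$ there is $n$ such that, for all $\nu'$ close enough to~$\nu$,
with $\bbP_{\nu'}$-probability at least $\theta(\nu)-\eps$ infinitely
many sites are reached from the origin by chains contained in
$\bbZ^2\times[-n,n]^{d-2}$.
\end{thm}

The law $\nu'$ need not be regular. So a frog model with $p<1$ that
can survive can still do so if the walks get a small drift, or if the
lifetimes and the numbers of frogs are truncated at a high level.

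Both theorems rest on an inequality that involves no geometry. Chains
and the relation $\to$ are defined as above for any family of subsets
$(R_x)_{x\in V}$ of a set~$V$.

\begin{thm}
\label{glue}
Let $V$ be finite and $a,\delta\in(0,1)$. Let $(R_x)_{x\in V}$ be
independent random subsets of~$V$, each of which is either
deterministic or empty with probability at least~$a$. Suppose that
$S,A,T\subset V$ satisfy
\[
\bbP[S\nto A]\le\delta\qquad\mbox{and}\qquad
\bbP[v\nto T]\le\delta\quad\mbox{for all }v\in A.
\]
Then $\bbP[S\nto T]\le2\delta^{a/1248}$.
\end{thm}

The point is that the bound does not depend on the size of~$A$. Kozma
and Nitzan~\cite{KN} conjectured a bound with this property for
Bernoulli percolation on undirected graphs, and showed that it
excludes percolation at the critical point of~$\bbZ^d$.
Theorem~\ref{glue} contains such a bound for all directed graphs as
well. We understand that the undirected case was settled in 2026. We
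claim no novelty for that case and use no result from that work.

The frog model presents two further difficulties. First, activation is
directed, so two clusters may meet without merging. Yet there is no
time direction which separates the explored region from the future, as
there is for the contact process~\cite{BG}. Second, the Harris--FKG
inequality fails for $\eta\equiv1$, since a frog that goes left does
not go right. Examples at the end of Section~\ref{gluing} show that
each of these features changes what is true.

Section~\ref{basics} collects the inequalities that we need.
Theorem~\ref{glue} is proved in Section~\ref{gluing}. In
Section~\ref{survival} we deduce Theorems~\ref{general}
and~\ref{main}, adapting the renormalization of~\cite{KN}, which in
turn builds on~\cite{BGN,GM}. Section~\ref{cont} treats frogs in
continuous time and the epidemic with removal.

\section{Basic facts}
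\label{basics}

We write $t_+=\max\{t,0\}$ and use the convention $0\cdot\infty=0$.
Given $a\in(0,1)$, put
\[
c=\frac a2,\qquad h(D)=\frac D{1+cD},\qquad h(\infty)=\frac1c .
\]
The function $h$ is increasing and concave on $[0,\infty]$.

\begin{lem}
\label{elem}
For $D\in[0,\infty]$ and $\alpha,\beta\ge0$,
\begin{align}
-\log\big(a+(1-a)e^{-D}\big)&\le(1-a)h(D),\label{el1}\\
\alpha^2h(D)&\le\beta^2D+\frac1c(\alpha-\beta)_+^2,\label{el2}\\
h(D)+\frac c2h(D)^2&\le\beta^2D+\frac2c(1-\beta)^2.\label{el3}
\end{align}
\end{lem}

\noindent{\it Proof.} It is enough to take $0<D<\infty$. Both sides
of~(\ref{el1}) vanish at zero, and their derivatives are ordered
because $1-a+ae^D\ge(1+cD)^2$. With $\gamma=(\alpha-\beta)_+$, the
Cauchy--Schwarz inequality gives
\[
\alpha^2\le(\beta+\gamma)^2\le(\beta^2D+\gamma^2/c)(1/D+c),
\]
which is~(\ref{el2}). Finally, the left side of~(\ref{el3}) is at most
\[
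\frac{h(D)}{1-ch(D)/2}=\frac D{1+cD/2}.
\]
So (\ref{el3}) follows from~(\ref{el2}) with $\alpha=1$ and with $c/2$
in place of~$c$. \qed

\subsection{On set functions}

Let $W$ be a finite set. We use two classical results.

\begin{thm}[\cite{AD}]
\label{four}
Let $f_1,\ldots,f_4$ be nonnegative functions on the subsets of~$W$
such that $f_1(O)f_2(O')\le f_3(O\cap O')f_4(O\cup O')$ for all
$O,O'$. Then $(\sum f_1)(\sum f_2)\le(\sum f_3)(\sum f_4)$, the sums
being over all subsets of~$W$.
\end{thm}

A set function $f$ is {\it submodular\/} if
$f(Y\cup Y')+f(Y\cap Y')\le f(Y)+f(Y')$ for all $Y,Y'$.

\begin{thm}[see~\cite{L}]
\label{lovasz}
Let $f$ be a finite increasing submodular function on the subsets
of~$W$, with $f(\emptyset)=0$. Then
\[
u\longmapsto\int_0^\infty f(\{v\in W:u(v)>t\})\,dt
\]
is increasing and convex on $[0,\infty)^W$.
\end{thm}

\subsection{On directed percolation}

The next lemma is a variant of the inequalities of van den Berg and
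Kahn~\cite{BK} and of van den Berg, H\"aggstr\"om and Kahn~\cite{BHK},
and we prove it by their method.

\begin{lem}
\label{bk}
Let the edges of a finite directed graph be open independently, with
arbitrary probabilities. Let $\sfN(X,Y)$ be the probability that no
open directed path, possibly of length zero, leads from $X$ to~$Y$.
Then
\begin{equation}
\label{bkeq}
\sfN(X,Y)\,\sfN(X',Y')\le
\sfN(X\cap X',Y\cup Y')\,\sfN(X\cup X',Y\cap Y').
\end{equation}
\end{lem}

\noindent{\it Proof.} We use induction on the number of vertices. We
may assume that $X\cap Y=X'\cap Y'=\emptyset$, since otherwise the
left side is zero. If $X\cap X'$ and $Y\cap Y'$ are both empty, the
right side is one. Reversing all edges exchanges the roles of the
$X$'s and the $Y$'s, so we may suppose that there is $z\in X\cap X'$.

Let $\pi$ be the law of the set $O$ of vertices other than~$z$ that
receive an open edge from~$z$. It is a product measure, so
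$\pi(O)\pi(O')=\pi(O\cap O')\pi(O\cup O')$. Let $\sfN'$ refer to the
graph with $z$ deleted. Then
\[
\sfN(X,Y)=\sum_O\pi(O)\,\sfN'\big((X\setminus\{z\})\cup O,Y\big),
\]
and the other three terms of~(\ref{bkeq}) have the same form. The four
summands satisfy the hypothesis of Theorem~\ref{four}. This follows
from the induction hypothesis, because $\sfN'$ is decreasing in its
first argument and
$(X\cup O)\cap(X'\cup O')\supset(X\cap X')\cup(O\cap O')$. \qed

\medskip

We also need the standard comparison with oriented site percolation of
high density; see~\cite{GM} for the coupling and~\cite{D} for the
contour estimate. Let $e_1,e_2$ be the first two coordinate vectors.

\begin{lem}
\label{oriented}
For every $\eps>0$ there is $\eps_1\in(0,1)$ with the following
property. Suppose that points $v\in\bbZ_+^2$ are examined one at a
time, in order of nondecreasing $v_1+v_2$ and starting from~$0$, and
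that $v\ne0$ is examined exactly when $v-e_1$ or $v-e_2$ has been found
good. If each examined point is good with conditional probability at
least $1-\eps_1$ given the past, then with probability at least
$1-\eps$ infinitely many points are good.
\end{lem}

\section{Gluing inequality}
\label{gluing}

Until the proof of Theorem~\ref{glue}, a {\it system\/} means a family
$(R_x)_{x\in V}$ of independent random subsets of a finite set~$V$,
with $\bbP[R_x=\emptyset]\ge a$ for {\it every\/}~$x$.

Lemma~\ref{bk} does not apply to a system directly, but it does after
conditioning. Write the law of $R_x$ as
$a\delta_\emptyset+(1-a)\pi'_x$, and let $\xi=(\xi_x)$ be independent
with laws~$\pi'_x$. Using independent coins, set $R_x=\xi_x$ with
probability $1-a$ and $R_x=\emptyset$ otherwise. Given~$\xi$, this is
percolation with independent edges: $x$ is joined to an auxiliary
vertex~$x'$ with probability $1-a$, and $x'$ is surely joined to each
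element of~$\xi_x$. Define
\[
\sfN_\xi(X,Y)=\bbP[X\nto Y\mid\xi],\qquad
F(X,Y)=-\bbE\log\sfN_\xi(X,Y).
\]
The function $F$ is nonnegative and increasing in both arguments. It
is finite exactly when $X\cap Y=\emptyset$, since then
$\sfN_\xi(X,Y)\ge a^{|X|}$. By Lemma~\ref{bk},
\begin{equation}
\label{Fsub}
F(X\cap X',Y\cup Y')+F(X\cup X',Y\cap Y')\le F(X,Y)+F(X',Y').
\end{equation}
In particular, $F(X,\cdot)$ is submodular.

Call $x$ {\it live\/} if $\bbP[R_x\ne\emptyset]>0$. Our inductions are
on the number of live vertices. Once a live vertex~$x$ has been
chosen, we put $\pi_R=\bbP[R_x=R]$, and sums over~$R$ run over the
values with $\pi_R>0$. A superscript $\circ$ refers to the system in
which $R_x$ is replaced by~$\emptyset$. If $x\in X$ and $R_x=R$, then
the cluster of~$X$ equals the cluster of $X\cup R$ in the new system.
For disjoint $X,Y$ let
\[
\Delta_R(X,Y)=F^\circ(X\cup R,Y)-F^\circ(X,Y)\in[0,\infty].
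\]

\begin{lem}
\label{step}
On disjoint pairs, $\Delta_R(X,Y)$ is decreasing in~$X$ and increasing
in~$Y$. If $x\in X$ and $X\cap Y=\emptyset$, then
\begin{equation}
\label{rec}
F(X,Y)\le F^\circ(X,Y)+\sum_R\pi_R\,h\big(\Delta_R(X,Y)\big).
\end{equation}
\end{lem}

\noindent{\it Proof.} Let $(X,Y)$ and $(X',Y')$ be disjoint pairs with
$X\subset X'$ and $Y'\subset Y$. Apply~(\ref{Fsub}) to the pairs
$(X\cup R,Y)$ and $(X',Y')$. Since $(X\cup R)\cap X'\supset X$, we get
\[
F^\circ(X,Y)+F^\circ(X'\cup R,Y')\le
F^\circ(X\cup R,Y)+F^\circ(X',Y'),
\]
that is, $\Delta_R(X',Y')\le\Delta_R(X,Y)$.

For the second claim, condition on the coin at~$x$:
\[
\sfN_\xi(X,Y)=\sfN^\circ_\xi(X,Y)\big(a+(1-a)e^{-D}\big),\qquad
D=\log\frac{\sfN^\circ_\xi(X,Y)}{\sfN^\circ_\xi(X\cup\xi_x,Y)} .
\]
By~(\ref{el1}), $F(X,Y)\le F^\circ(X,Y)+(1-a)\bbE h(D)$. The function
$\sfN_\xi^\circ$ does not depend on~$\xi_x$, so
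$\bbE[D\mid\xi_x=R]=\Delta_R(X,Y)$. Now use Jensen's inequality, and
note that $\Delta_\emptyset=0$ and that $(1-a)\pi'_x(R)=\pi_R$ for
$R\ne\emptyset$. \qed

\medskip

The next lemma says that conditioning on~$\xi$ changes the exponent by
at most a constant factor. It is close in spirit to reverse
hypercontractivity~\cite{MOS}.

\begin{lem}
\label{compare}
Fix $T\subset V$ and put $G(X)=e^{-cF(X,T)}$. If $x\in X$ is live, then
\begin{equation}
\label{super}
\sum_R\pi_R\,G^\circ(X\cup R)\le G(X).
\end{equation}
For every $X\subset V$,
\begin{equation}
\label{sandwich}
e^{-F(X,T)}\le\bbP[X\nto T]\le e^{-cF(X,T)}.
\end{equation}
\end{lem}

\noindent{\it Proof.} All terms vanish if $X$ meets~$T$. Otherwise,
with $\Delta_R=\Delta_R(X,T)$,
\[
\sum_R\pi_Re^{-c\Delta_R}\le\sum_R\frac{\pi_R}{1+c\Delta_R}
=1-c\sum_R\pi_Rh(\Delta_R)\le\exp\Big\{-c\sum_R\pi_Rh(\Delta_R)\Big\}.
\]
Multiplying by $G^\circ(X)$ and using~(\ref{rec}) gives~(\ref{super}).

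The first inequality in~(\ref{sandwich}) is Jensen's. The second is an
equality if $X$ contains no live vertex. Otherwise it follows by
induction from~(\ref{super}), since
$\bbP[X\nto T]=\sum_R\pi_R\bbP^\circ[X\cup R\nto T]$. \qed

\medskip

Since $F(X,\cdot)$ is subadditive, (\ref{sandwich}) yields a substitute
for the Harris--FKG inequality:
\begin{equation}
\label{sqrt}
\prod_{i=1}^k\bbP[X\nto T_i]\le\bbP[X\nto T_1\cup\cdots\cup T_k]^{\,c}.
\end{equation}

We come to the main estimate. Suppose that a set $\bar v\subset V$ is
attached to each $v\in V$. Call $X$ {\it closed\/} if
$\bar v\subset X$ for all $v\in X$. Unions of closed sets are closed.
Fix~$T$. For a closed set $S$ disjoint from~$T$, put
\[
Z=\bbP[S\nto T]>0,\qquad M(v)=\frac{G(S\cup\bar v)}Z,\qquad
u(v)=(1-M(v))_+ ,
\]
and let $A_t=\{v:u(v)>t\}$ for $t\ge0$. By~(\ref{sandwich}) we have
$u=0$ on~$S$, so $A_t\cap S=\emptyset$. Define
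\[
\Psi=\int_0^13t^2F(S,A_t)\,dt .
\]
Thus $\Psi$ measures how firmly $S$ is connected to vertices that would
improve its chance of reaching~$T$.

The idea is to reveal the cluster of~$S$ one vertex at a time, under
the law conditioned on $S\nto T$. At the end $\Psi=0$. We show that the
expected decrease of~$\Psi$ is paid for by the relative entropy of the
revealed variables, whose total is $\log(1/Z)$.

\begin{lem}
\label{key}
Suppose that every $R_x$ is almost surely closed. Then, for every
closed $S$ disjoint from~$T$,
\begin{equation}
\label{keyeq}
\Psi+12F(S,T)\le\frac{78}c\log\frac1Z .
\end{equation}
\end{lem}

\noindent{\it Proof.} If $S$ contains no live vertex, both sides are
zero. Otherwise choose a live $x\in S$, and assume the lemma for the
system with $R_x$ replaced by~$\emptyset$. Put
\[
Z_R=\bbP^\circ[S\cup R\nto T],\qquad\rho_R=Z_R/Z,\qquad
q_R=\pi_R\rho_R .
\]
Then $\sum_Rq_R=1$. If $q_R>0$, the set $S\cup R$ is closed and
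disjoint from~$T$, and we write $M_R$, $u_R$, $\Psi_R$ for the
quantities associated with it in the new system. Sums with weights
$q_R$ run over these~$R$ only. Let
\[
{\cal E}=\sum_R\pi_R(1-\sqrt{\rho_R})^2,\qquad
\kappa=\sum_R\pi_R\,h\big(\Delta_R(S,T)\big).
\]
Since $\rho\log\rho-\rho+1\ge(1-\sqrt\rho)^2$ for $\rho\ge0$, we have
\begin{equation}
\label{entropy}
\log\frac1Z-\sum_Rq_R\log\frac1{Z_R}
=\sum_R\pi_R\rho_R\log\rho_R\ge{\cal E}.
\end{equation}

\medskip\noindent{\it First step: the change in $F(S,T)$.}

\noindent
Apply~(\ref{el3}) with $D=\Delta_R(S,T)$ and $\beta=\sqrt{\rho_R}$, and
average with weights~$\pi_R$. By Jensen's inequality,
\[
\kappa+\frac c2\kappa^2\le\sum_Rq_R\Delta_R(S,T)+\frac2c{\cal E}.
\]
By~(\ref{rec}), $F(S,T)\le F^\circ(S,T)+\kappa$. Hence
\begin{equation}
\label{one}
F(S,T)+\frac c2\kappa^2\le\sum_Rq_RF^\circ(S\cup R,T)+\frac2c{\cal E}.
\end{equation}

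\medskip\noindent{\it Second step: the change in $u$.}

\noindent
By~(\ref{super}), $\sum_Rq_RM_R(v)\le M(v)$. The function
$s\mapsto(1-s)_+^3$ is decreasing and convex, so
\begin{equation}
\label{convex}
u^3\le\sum_Rq_Ru_R^3 .
\end{equation}

We also need a bound for each single~$R$. If $\bar v\cap T=\emptyset$,
then $\Delta_{R'}(S\cup\bar v,T)\le\Delta_{R'}(S,T)$ for all~$R'$, by
Lemma~\ref{step}. So~(\ref{rec}) gives
\[
F(S\cup\bar v,T)\le F^\circ(S\cup\bar v,T)+\kappa
\le F^\circ(S\cup R\cup\bar v,T)+\kappa .
\]
Thus $M(v)\ge\rho_Re^{-c\kappa}M_R(v)$ whenever $q_R>0$. This also holds
if $\bar v$ meets~$T$, as both sides then vanish. It follows that
\[
u(v)-u_R(v)=\min\{M_R(v),1\}-\min\{M(v),1\}\le(1-\rho_Re^{-c\kappa})_+ .
\]
The right side is at most $(1-\rho_R)_++c\kappa$. Therefore
\begin{equation}
\label{drop}
u_R\ge u-w_R,\qquad\mbox{where }\ w_R=2|1-\sqrt{\rho_R}|+c\kappa .
\end{equation}
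We define $w_R$ by the same formula when $q_R=0$.

\medskip\noindent{\it Third step: the change in $\Psi$.}

\noindent
For $f:V\setminus S\to[0,\infty)$ let
$I(f)=\int_0^\infty F^\circ(S,\{f>t\})\,dt$. By~(\ref{rec}),
\begin{equation}
\label{up}
\Psi\le I(u^3)+\sum_R\pi_R\int_0^13t^2h\big(\Delta_R(S,A_t)\big)\,dt .
\end{equation}
By Theorem~\ref{lovasz} and~(\ref{convex}),
\begin{equation}
\label{mid}
I(u^3)\le\sum_Rq_RI(u_R^3).
\end{equation}
Let $q_R>0$. By~(\ref{drop}), $\{u_R>t\}\supset A_{t+w_R}$. Since
$\Delta_R(S,\cdot)$ is increasing,
\begin{align}
\Psi_R&=I(u_R^3)+\int_0^13t^2\Delta_R(S,\{u_R>t\})\,dt\nonumber\\
&\ge I(u_R^3)+\int_0^13(t-w_R)_+^2\,\Delta_R(S,A_t)\,dt .\label{down}
\end{align}
Now apply~(\ref{el2}) to the integrand in~(\ref{up}), with $\alpha=t$
and $\beta=\sqrt{\rho_R}\,(t-w_R)_+$. For $0\le t\le1$ we have
\[
(\alpha-\beta)_+\le|1-\sqrt{\rho_R}|+w_R=3|1-\sqrt{\rho_R}|+c\kappa ,
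\]
so, for every $R$,
\[
\pi_R\,t^2h\big(\Delta_R(S,A_t)\big)\le
q_R(t-w_R)_+^2\Delta_R(S,A_t)
+\frac{\pi_R}c\Big(18(1-\sqrt{\rho_R})^2+2c^2\kappa^2\Big).
\]
Together with (\ref{up})--(\ref{down}), this gives
\begin{equation}
\label{three}
\Psi\le\sum_Rq_R\Psi_R+\frac{54}c{\cal E}+6c\kappa^2 .
\end{equation}

\medskip\noindent{\it Conclusion.}

\noindent
Add twelve times~(\ref{one}) to~(\ref{three}). The terms with
$\kappa^2$ cancel, and we obtain
\[
\Psi+12F(S,T)\le\sum_Rq_R\big(\Psi_R+12F^\circ(S\cup R,T)\big)
+\frac{78}c{\cal E}.
\]
The induction hypothesis and~(\ref{entropy}) now give~(\ref{keyeq}).
\qed

\medskip

\noindent{\it Proof of Theorem~\ref{glue}.} We first remove the set
$V_0$ of vertices whose $R_x$ is deterministic. For $X\subset V$ let
$\bar X$ be the smallest superset of~$X$ that contains $R_y$ for each
of its elements $y\in V_0$. Take $\bar v=\overline{\{v\}}$. Every set
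$\bar X$ is then closed. Replace $R_x$ by $\bar R_x$ for $x\notin V_0$,
and by $\emptyset$ for $x\in V_0$. The result is a system to which
Lemma~\ref{key} applies, and the original cluster of any set~$X$ is the
new cluster of~$\bar X$. So we may assume that $S$ is closed, that
$\bbP[S\nto A]\le\delta$, and that $\bbP[\bar v\nto T]\le\delta$ for all
$v\in A$.

Let $Z=\bbP[S\nto T]$. If $Z\le2\delta^c$, we are done. Otherwise
$S\cap T=\emptyset$, and for $v\in A$ we get from~(\ref{sandwich}) that
\[
G(S\cup\bar v)\le G(\bar v)\le\bbP[\bar v\nto T]^c\le\delta^c<Z/2 .
\]
So $A\subset A_t$ for $t\le1/2$. By (\ref{sandwich}) and
Lemma~\ref{key},
\[
\frac18\log\frac1\delta\le\frac18F(S,A)\le\Psi\le\frac{78}c\log\frac1Z .
\]
Hence $Z\le\delta^{c/624}=\delta^{a/1248}$. \qed

\medskip

\noindent{\it Remarks.} (1) The theorem applies with $a=1/2$ to every
finite directed graph with independent edges. Indeed, split each edge
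that is not surely open into parallel edges of probability at most
$1/2$. Represent each such edge $(x,y)$ by a new vertex that surely
belongs to~$R_x$ and whose own set is $\{y\}$ or~$\emptyset$. Undirected
graphs are included, because replacing each edge by two independent
opposite edges does not change the law of the cluster of a set.

(2) The sharp inequality
$\bbP[o\to b]\ge\bbP[o\to A]\min_{v\in A}\bbP[v\to b]$, proposed
in~\cite{KN} for undirected graphs, is false for directed ones. Take
$A=\{v_1,v_2\}$, let the edges $(o,v_i)$ and $(v_i,b)$ have probability
$1/2$, and let the edges $(v_i,o)$ be surely open. The two sides are
$14/32$ and $15/32$.

(3) The dependence on $a$ cannot be removed. In a binary tree of
depth~$n$, let each inner vertex point to one uniformly chosen child.
Let each leaf point to all its ancestors and, with probability $1/2$,
to an extra vertex~$b$. The root surely reaches a leaf, and a given
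leaf fails to reach~$b$ with probability $\frac12(\frac34)^n$. But the
root reaches~$b$ with probability only~$1/2$.

\section{Survival probability}
\label{survival}

We return to $\bbZ^d$. Let $\|\cdot\|$ be the supremum norm and
$\partial\La_n=\La_n\setminus\La_{n-1}$. For
$x\in\Omega\subset\bbZ^d$, let $R_x^\Omega$ be the connected component
of~$x$ in $(R_x\cup\{x\})\cap\Omega$, with $x$ removed. We write
$S\tin\Omega T$ and $C^\Omega(S)$ for the connections and clusters
defined by these sets. They increase with~$\Omega$ and depend only on
the ranges of sites in~$\Omega$. If $S$ is connected, so is
$C^\Omega(S)$.

Let $S\subset\Omega_1\subset\Omega$, and let $B$ be the set of sites of
$\Omega\setminus\Omega_1$ that have a neighbour in~$\Omega_1$. Then
\begin{equation}
\label{exit}
C^\Omega(S)\not\subset\Omega_1\quad\Longrightarrow\quad
S\tin{\Omega_1\cup B}B .
\end{equation}
To see this, follow a chain that leaves $\Omega_1$ up to its first
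site~$x$ with $R_x^\Omega\not\subset\Omega_1$. Then follow a lattice
path in $R_x^\Omega\cup\{x\}$ from~$x$ until it first
leaves~$\Omega_1$.

The first lemma is the form of Theorem~\ref{glue} that we use on the
lattice. It is important that $\delta$ does not depend on~$m$.

\begin{lem}
\label{extend}
Let $\nu$ be regular and $\eps\in(0,1)$. There is $\delta\in(0,\eps]$
such that, for every $m\ge1$, there are $L_0$ and a neighbourhood
$\cal U$ of~$\nu$ for which the following holds whenever $L\ge L_0$ and
$\nu'\in\cal U$.

Let $\Omega$ be finite, let $\Gamma,S,B,T\subset\Omega$, and put
$B^+=B+\La_L$. Under $\bbP'$, let the ranges of the sites of~$\Gamma$
be fixed, and let the other ranges be as under~$\bbP_{\nu'}$. Suppose
that
\begin{itemize}
\item[{\rm(a)}] $B^++\La_m\subset\Omega\setminus\Gamma$;
\item[{\rm(b)}] $S$ is a translate of $\La_L$, or a single site outside
$B^+$;
\item[{\rm(c)}] $\bbP'[S\tin\Omega B]\ge1-\delta$;
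\item[{\rm(d)}] $\bbP'[x+\La_m\tin\Omega T]\ge1-\delta$ for all
$x\in B^+$.
\end{itemize}
Then $\bbP'[S\tin\Omega T]\ge1-\eps$.
\end{lem}

\noindent{\it Proof.} Let $a=\nu[R=\emptyset]/2$, and choose
$\delta\le\eps$ with $2(2\delta)^{a/1248}\le\eps$. Let $\cal U$ consist
of the laws $\nu'$ with $\nu'[R=\emptyset]>a$ and
$\sigma_m(\nu')>\sigma_m(\nu)/2$. Choose $L_0$ with
$(1-\sigma_m(\nu)/2)^{L_0}\le\delta$.

The cluster $C^\Omega(S)$ is connected. If it meets~$B$, then it has at
least $L$ sites in~$B^+$: by~(b), either it contains a path from $B$ to
the complement of~$B^+$, or $S$ is a translate of $\La_L$ inside~$B^+$.

Call $x\in B^+$ a {\it seed\/} if $R_x\cup\{x\}\supset x+\La_m$.
Explore the cluster by revealing one range at a time. Each explored
site of $B^+$ is a seed with conditional probability $\sigma_m(\nu')$.
Together with~(c), this shows that the cluster contains a seed with
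probability at least $1-2\delta$.

For each $x\in B^+$ add a vertex $x^*$ with the deterministic set
$x+\La_m$, and add $x^*$ to $R_x^\Omega$ if $x$ is a seed. This creates
no new connections between sites of~$\Omega$. Now apply
Theorem~\ref{glue} with $A=\{x^*:x\in B^+\}$ and with $2\delta$ in
place of~$\delta$. \qed

\medskip

A {\it patch\/} of $\partial\La_n$ is a set
$\{y:s_ky_k=n,\ 0\le s_iy_i\le n\mbox{ for all }i\}$, where
$1\le k\le d$ and $s\in\{-1,1\}^d$. The $d2^d$ patches cover
$\partial\La_n$.

\begin{lem}
\label{patch}
Let $\nu$ be regular and $\theta(\nu)>0$. For every $\delta>0$ there is
$m\ge1$ such that $\bbP_\nu[\La_m\tin{\La_n}P]\ge1-\delta$ for all
$n>m$ and all patches $P$ of~$\partial\La_n$.
\end{lem}

\noindent{\it Proof.} By ergodicity, almost surely some site has an
infinite cluster. So $\gamma_m=\bbP_\nu[|C(\La_m)|<\infty]$ tends to
zero. By~(\ref{exit}), the event $\La_m\tin{\La_n}\partial\La_n$ has
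probability at least $1-\gamma_m$. By~(R1), all patches are missed with
the same probability. By~(\ref{sqrt}) with $a=\nu[R=\emptyset]/2$, this
probability is at most $\gamma_m^{c/(d2^d)}$. \qed

\medskip

Next we show that a large box sends a chain along any corridor whose
length is a bounded multiple of its width. An {\it $(r,J)$-route\/} is
a sequence of sites $z_0,\ldots,z_J$ with $\|z_i-z_{i-1}\|\le r$;
repetitions are allowed. Its {\it corridor\/} is
$\bigcup_i(z_i+\La_{8r})$.

\begin{lem}
\label{corridor}
Let $\nu$ be regular and $\theta(\nu)>0$. For all $\eps\in(0,1)$ and
$J\ge1$ there are $M$ and $r_0$ such that, for every integer $r\ge r_0$
and every $(r,J)$-route with corridor~$\Omega$,
\[
\bbP_\nu\big[z_0+\La_M\tin\Omega z_J+\La_{4r}\big]\ge1-\eps .
\]
\end{lem}

\noindent{\it Proof.} Put $\delta_{dJ}=\eps$. Going backwards, let
$\delta_{l-1}\le\delta_l$ be the number that Lemma~\ref{extend} assigns
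to~$\delta_l$. Take $m$ from Lemma~\ref{patch} for~$\delta_0$. Take $L$
large enough for all $dJ$ instances of Lemma~\ref{extend} with
this~$m$. Set $M=L$, $r_0=dL+m$ and $S=z_0+\La_M$. For $0\le k\le d$
let
\[
B_k=\{x:|x_j|\le2r+kL\mbox{ for }j\le k,\ \
|x_j|\le4r+kL\mbox{ for }j>k\}.
\]
Then $B_0=\La_{4r}$ and $B_d\subset\La_{3r}$.

Let $1\le k\le d$ and $x\in B_{k-1}+\La_L$. Choose signs with
$s_jx_j\le0$ for all~$j$, and let $P$ be the patch of
$\partial\La_{2r}$ given by $k$ and~$s$. For $y\in P$ we have
\[
|x_j+y_j|\le\max\{|x_j|,2r\}\ \mbox{ for all }j,\qquad
|x_k+y_k|=\big||x_k|-2r\big|\le2r+kL .
\]
So $x+P\subset B_k$. Also $x+\La_{2r}\subset\La_{8r}$. In view of
Lemma~\ref{patch}, conditions (a), (b) and (d) of Lemma~\ref{extend}
therefore hold with $\delta_0$ for $\Gamma=\emptyset$,
$B=z_i+B_{k-1}$ and $T=z_i+B_k$.

Applying that lemma for $k=1,\ldots,d$, we see that if $S$ reaches
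$z_i+\La_{4r}$ in~$\Omega$ with probability at least $1-\delta_{di}$,
then it reaches $z_i+\La_{3r}\subset z_{i+1}+\La_{4r}$ with probability
at least $1-\delta_{d(i+1)}$. Since $S$ meets $z_0+\La_{4r}$, the lemma
follows by induction on~$i$. \qed

\medskip

Each use of Lemma~\ref{extend} enlarges the error from $\delta$
to~$\eps$. To continue indefinitely we must bring it back to~$\delta$,
and for this we use a device from~\cite{KN}. A cluster that crosses
many layers is likely to have had, at one of them, a conditional
probability at least $1-\delta$ of crossing.

\medskip

\noindent{\it Proof of Theorem~\ref{general}.} Whether $|C(0)|\ge n$ is
decided by exploring at most $n$ ranges, so $\bbP_\nu[|C(0)|\ge n]$ is
continuous in~$\nu$. As an infimum of these functions, $\theta$ is
upper semicontinuous on~$\cal P$. It remains to prove the statement
about slabs, which implies lower semicontinuity at~$\nu$. We may assume
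that $\theta(\nu)>0$.

\medskip\noindent{\it Choice of constants.}

\noindent
Fix $\eps>0$ and make the following choices in order.
\begin{itemize}
\item Take $\eps_1$ from Lemma~\ref{oriented}, and $\delta$ from
Lemma~\ref{extend} applied with $\eps_1/4$.
\item Take $K\ge1$ with $(1-\delta)^K\le\eps_1/4$, and put $J=90(K+2)$.
\item Take $M,r_0$ from Lemma~\ref{corridor} applied with $\delta/2$
and~$J$.
\item Take $L=L_0$ and $\cal U$ from Lemma~\ref{extend} with $m=M$.
\item Let $\cal A$ be the set of configurations of ranges in $\La_k$
that have positive $\bbP_\nu$-probability and give $\{|C(0)|=\infty\}$
conditional probability at least $1-\delta/2$. By L\'evy's zero-one
law, we can take $k$ with $\bbP_\nu[{\cal A}]\ge\theta(\nu)-\eps$.
\item Take an integer $r\ge\max\{r_0,k,L+M\}$, and put $N=10(K+2)r$.
\end{itemize}
Note that $J=9N/r$. If $\nu'\in\cal U$ is close enough to~$\nu$, then
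under $\bbP_{\nu'}$:
\begin{itemize}
\item[(i)] the event in Lemma~\ref{corridor} has probability at least
$1-\delta$ for every $(r,J)$-route;
\item[(ii)] $\cal A$ has probability at least $\theta(\nu)-2\eps$, and
given any configuration in~$\cal A$, the event
$0\tin{\La_N}\partial\La_N$ has probability at least $1-\delta$.
\end{itemize}
Indeed, these events depend on a bounded number of ranges, and the
bounds hold with room to spare for~$\nu$; in~(ii) we
use~(\ref{exit}). From now on we work with such a~$\nu'$.

\medskip\noindent{\it The exploration.}

\noindent
Regard $\bbZ_+^2$ as a subset of $\bbZ^2\times\{0\}^{d-2}$, and put
$Q_v=6Nv+\La_{2N}$. For $v\in\bbZ_+^2$ and $e\in\{e_1,e_2\}$, write
sites as $6Nv+te+y$ with $y\perp e$. Define a bridge, tubes inside it,
and their end faces by
\begin{align*}
W(v,e)&=\{2N<t<4N,\ \|y\|\le2N\},\\
H_j(v,e)&=\{2N<t\le2N+10rj,\ \|y\|\le N\},&&0\le j\le K+2,\\
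B_j(v,e)&=\{t=2N+10rj,\ \|y\|\le N\},&&1\le j\le K.
\end{align*}
The cubes and bridges are pairwise disjoint, and they lie in the slab
$\bbZ^2\times[-2N,2N]^{d-2}$. Let
\[
T(v,e)=6Nv+(3N-10r)e+\La_{4r}\ \subset\ H_{K+2}(v,e)\setminus H_K(v,e).
\]

We reveal ranges step by step. Some points $v$ will be declared
{\it ready}, and each of them receives a region $U_v$ and a set
$B_v\subset U_v$. First reveal the ranges in~$\La_k$, and stop unless
$\cal A$ occurs. If it does, declare $0$ ready, with
$U_0=Q_0\setminus\La_k$ and $B_0=\partial\La_N$.

Ready points are examined once each, in the order of
Lemma~\ref{oriented}. To examine~$v$, let $\Gamma$ be the set of sites
revealed so far. Reveal $U_v$ and put $\Gamma'=\Gamma\cup U_v$. For
each $e\in\{e_1,e_2\}$, omitting $(v,e)$ from the notation, define
\[
E_j=\big\{0\tin{\Gamma'\cup H_j}B_j\big\},\qquad
X_j=\bbP_{\nu'}\big[E_j\bigm|R_x,\ x\in\Gamma'\cup H_{j-1}\big],
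\qquad1\le j\le K,
\]
where $\Gamma'$ is treated as a fixed set. For $j=1,\ldots,K$ in turn,
reveal $H_{j-1}$, and halt at the first $j$ with $X_j\ge1-\delta$. Call
$v$ {\it good\/} if such an index exists for both choices of~$e$. In
that case each $w=v+e$ that is not yet ready is declared ready, with
\[
U_w=Q_w\cup\big(W(v,e)\setminus H_{j-1}(v,e)\big),\qquad B_w=B_j(v,e),
\]
where $j$ is the halting index for~$e$.

The examination of a point reveals sites only in its cube, in the
bridge through which it became ready, and in its two outgoing tubes.
So when the examination of~$v$ begins, $U_v$ and both bridges $W(v,e)$
are disjoint from~$\Gamma$. Let $\bbP'$ be the conditional law at that
moment. Under $\bbP'$ the unrevealed ranges are independent and have
their original laws. Moreover,
\begin{equation}
\label{ready}
\bbP'\big[0\tin{\Gamma\cup U_v}B_v\big]\ge1-\delta .
\end{equation}
For $v=0$ this follows from~(ii). For $v\ne0$, the event $E_j$ that
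made $v$ ready implies the event in~(\ref{ready}). Its conditional
probability is still~$X_j$, because the layer
$H_j\setminus H_{j-1}\subset U_v$ has not been revealed in the
meantime.

\medskip\noindent{\it An examined point is likely to be good.}

\noindent
Fix $e$ and let $\Omega=\Gamma\cup U_v\cup H_{K+2}(v,e)$. We apply
Lemma~\ref{extend} with $S=\{0\}$, $B=B_v$, $T=T(v,e)$ and $m=M$. We
have $B_v+\La_{9r}\subset U_v$ and $0\in\Gamma$, which gives (a)
and~(b). Condition (c) follows from~(\ref{ready}).

By~(i), condition (d) holds if each $x\in B_v+\La_L$ is joined to the
centre of $T(v,e)$ by an $(r,J)$-route whose corridor lies in
$U_v\cup H_{K+2}(v,e)$. Suppose first that $v$ was made ready by
$v-e'$. Move from $x$ in the direction $e'$ until that coordinate
agrees with the one of $6Nv$, then move to $6Nv$, and then move in the
direction~$e$. The three parts have lengths at most $4N$, $2N$
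and~$3N$. If $v=0$, make one step to $\partial\La_N$, move along
$\partial\La_N$ to~$Ne$, and then move in the direction~$e$. As
$d\ge2$, these parts can be taken of lengths at most $r$, $4N$
and~$2N$. In both cases $J$ steps suffice. The corridor lies where
required, because $B_v+\La_{9r}\subset U_v$ and $N\ge30r$.

Therefore $\bbP'[0\tin\Omega T(v,e)]\ge1-\eps_1/4$. On this event all of
$E_1,\ldots,E_K$ occur. This is~(\ref{exit}) with
$\Omega_1=\Gamma'\cup(H_j\setminus B_j)$: since $\Gamma'$ misses
$W(v,e)$, the sites of $\Omega\setminus\Omega_1$ adjacent to $\Omega_1$
are exactly those of~$B_j$. On the other hand, $E_j$ is determined by
the ranges in $\Gamma'\cup H_j$. Conditioning layer by layer gives
\[
\bbP'\big[E_j\mbox{ occurs and }X_j<1-\delta\mbox{ for all }j\le K\big]
\le(1-\delta)^K\le\eps_1/4 .
\]
So a halting index for $e$ exists with probability at least
$1-\eps_1/2$, and $v$ is good with probability at least $1-\eps_1$.

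\medskip\noindent{\it Conclusion.}

\noindent
By (ii) and Lemma~\ref{oriented}, with probability at least
$\theta(\nu)-3\eps$ there are infinitely many good points. Let $v$ be
good, with halting index $j$ for~$e_1$. Since $X_j>0$, some choice of
the ranges in $H_j\setminus H_{j-1}$ produces a chain from $0$
to~$B_j$. Up to its first site in that layer, this chain uses only
revealed ranges. So the origin is actually joined to $W(v,e_1)$ by a
chain in the slab. The bridges are disjoint and $\eps$ is arbitrary,
so the theorem is proved. \qed

\medskip

\noindent{\it Proof of Theorem~\ref{main}.} For $0\le p<1$ let
$\nu_p\in\cal P$ be the law of~$R_0$. Construct the lifetimes for
all~$p$ from the same uniform variables. As $p'\to p$, the finitely many
lifetimes of the frogs at the origin almost surely become equal to
their values at~$p$. So $p\mapsto\nu_p$ is continuous.

For $0<p<1$ the law $\nu_p$ is regular. It is symmetric, we have
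$\nu_p[R=\emptyset]=\bbE(1-p)^\eta>0$, and a frog follows any given
finite path with positive probability. By Theorem~\ref{general},
$\theta$ is continuous on $(0,1)$. It is continuous at zero because it
is upper semicontinuous and $\theta(0)=0$. Finally, $p_c<1$
by~\cite{AMP2}, and $\theta$ vanishes at zero and on $[0,p_c)$. Hence
$\theta(p_c)=0$. \qed

\section{Remarks about continuous time}
\label{cont}

Only the ranges enter Theorem~\ref{general}, so it applies equally to
frogs that jump in continuous time. In the model of~\cite{ARHS,MK},
each site holds a Poisson number of frogs with mean~$\lambda$, and an
activated frog jumps at rate one during a time~$t$. The law of the
range is regular and depends continuously on $(\lambda,t)$. So for
$d\ge2$ the survival probability is jointly continuous on
$(0,\infty)^2$, and it vanishes on the critical curve.

A related model is the epidemic with removal~\cite{Ku,CD}. An infected
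site infects each neighbour at rate~$\lambda$ during a random time
in $(0,\infty)$, and is then removed. The infectious periods are
i.i.d. Here $R_0$ is a subset of the set $\cal N$ of neighbours of the
origin, so (R3) fails. The next theorem shows that the survival
probability is nevertheless continuous in~$\lambda$ for every $d\ge2$.

\begin{thm}
\label{sir}
Theorem~\ref{general} remains true if {\rm(R3)} is replaced by the
conditions $\nu[R\subset{\cal N}]=1$ and $\nu[R={\cal N}]>0$.
\end{thm}

\noindent{\it Proof.} Replacing $R$ by $R\cap\cal N$ shrinks the
clusters and does not increase the distance from $\nu'$ to~$\nu$. So we
may assume that all ranges consist of neighbours. Condition (R3) was
used only to prove Lemma~\ref{extend}, and it suffices to prove that
lemma in the present setting. As in~\cite{KN}, we condition on the
ranges near~$B$.

Let $a=\nu[R=\emptyset]/2$. Let $\cal U$ be given by
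$\nu'[R=\emptyset]>a$ and $\nu'[R={\cal N}]>\nu[R={\cal N}]/2$. Choose
$\delta\le\eps$ such that $\gamma=(5\sqrt\delta)^{1/2}$ satisfies
$\gamma+2\gamma^{a/1248}\le\eps$. Call a translate of $\La_m$
{\it full\/} if $R_x=x+\cal N$ at each of its sites, and let $\sigma$ be
the probability of this. Choose $l$ with $4/(l\sigma)\le\delta$ for all
$\nu'\in\cal U$. Put $k=l|\La_{4m}|$, and take
$L_0\ge2m+a^{-k}/\delta$. All connections below are in~$\Omega$.

Let $D_i=B+\La_i$. If $S$ meets $D_{L-m}$, then by~(b) it contains a
cube $x+\La_m$ with $x\in B^+$, and (d) gives the result. So suppose
that it does not. For $m\le i\le L-m$, let $Y_i$ be the set of sites
of~$D_i$ reached from~$S$ by a chain whose earlier sites all lie
outside~$D_i$. Then $Y_i\subset D_i\setminus D_{i-1}$, and $Y_i$ is
independent of the ranges in~$D_i$. The events
\[
\{0<|Y_i|<k\mbox{ and }R_y=\emptyset\mbox{ for all }y\in Y_i\}
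\]
are disjoint, so $\sum_i\bbP'[0<|Y_i|<k]\le a^{-k}$. Using also~(c), we
can fix $i$ with $\bbP'[|Y_i|<k]\le2\delta$.

Let $\cal F$ be the $\sigma$-field generated by the ranges in~$D_i$,
and put
\[
A=\{y\in D_i:\bbP'[y\nto T\mid{\cal F}]\le\sqrt\delta\}.
\]
Each $y\in D_i$ lies in a cube $x+\La_m\subset D_i$ with $x\in B^+$. Fix
one such cube for each~$y$. If it is full, then $y$ reaches all of it.
Conditioning on fullness only enlarges the ranges, so by (d) and
Markov's inequality,
\[
\bbP'[\mbox{the cube of $y$ is full and }y\notin A]\le\sigma\sqrt\delta .
\]
Given $Y_i$ with $|Y_i|\ge k$, select $l$ of its sites with disjoint
cubes. By Chebyshev's inequality, more than $l\sigma/2$ of these cubes
are full, except with probability~$\delta$. By Markov's inequality,
fewer than $l\sigma/2$ of them are full with $y\notin A$, except with
probability $2\sqrt\delta$. Hence
$\bbP'[S\nto A]\le3\delta+2\sqrt\delta\le\gamma^2$.

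So $\bbP'[S\nto A\mid{\cal F}]\le\gamma$ with probability at least
$1-\gamma$. On this event apply Theorem~\ref{glue} conditionally
on~$\cal F$. We get
$\bbP'[S\nto T]\le\gamma+2\gamma^{a/1248}\le\eps$. \qed

\end{document}
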